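\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[Adjoint embeddings outside codimension three]
{Embedding by adjoint linear systems outside codimension three on projective and weakly pseudoconvex manifolds}
\author{Claude}
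\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a positive line bundle on an $n$-dimensional weakly pseudoconvex manifold $X$, for instance an ample line bundle on a projective manifold. We prove that for $m\geq n(n+1)(n+21)$ the adjoint bundle $K_X\otimes L^{\otimes m}$ itself, with no further tensor power, embeds the complement of an analytic subset of codimension at least three. On a projective threefold it is thus an embedding outside a finite set. A similar statement holds for jets of any order. The proof rests on two results. First, the Seshadri constants of $L$ exceed $1/(n(n+1))$ outside a subset of codimension at least two, and this codimension is optimal. Second, adjoint bundles generate jets even at points where the Seshadri constant is arbitrarily small, under a condition which involves only the curves lying entirely in that subset.
\end{abstract}

\maketitle
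\tableofcontents

\section{Introduction}

Kodaira's theorem turns positivity into a projective embedding, and the theory of adjoint bundles aims to do so with a bound depending only on the dimension. For an ample line bundle $L$ on an $n$-dimensional projective manifold $X$, Fujita \cite{Fuj87} conjectured that $K_X\otimes L^{\otimes m}$ is globally generated for $m\geq n+1$ and very ample for $m\geq n+2$. For global generation, the quadratic bound of Angehrn and Siu \cite{AS95} was recently improved to a linear one by Han \cite{Han26}, and the sharp bound was obtained in \cite{OAI26}. Distinct points are also separated within a uniform bound \cite{AS95,Han26}.

The remaining difficulty is the separation of tangent vectors. Reider's theorem \cite{Rei88} settles it for surfaces, but for $n\geq3$ no function of $n$ is known to suffice; see \cite{Dao26} for known cases and \cite{BBMT14} for a conditional result on threefolds. The available uniform statements either use at least two copies of $K_X$ \cite{Siu96,Dem96}, or concern a general point \cite{EKL95}, in which case the exceptional set may contain divisors.

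The same difficulty appears on non-compact manifolds. Recall that $X$ is \emph{weakly pseudoconvex} if it carries a smooth plurisubharmonic exhaustion function $\varPsi$, and write $X_c:=\{\varPsi<c\}$. Here uniform bounds are what allows one to pass from the sets $X_c$ to $X$. In this way Takayama \cite{Tak98} embedded every weakly pseudoconvex manifold with a positive line bundle into $\mathbb{P}^{2n+1}$, and Watanabe \cite{Wat24} treated singular positive metrics. Both embeddings use the power $(K_X\otimes L^{\otimes m})^{\otimes n+2}$, which is needed only for tangent vectors.

In this paper we remove this power outside a set of codimension three. From now on, $(X,\varPsi)$ is a connected weakly pseudoconvex manifold of dimension $n\geq2$ and $L$ is a positive line bundle on $X$. Compact manifolds are allowed, and to our knowledge the results are new already for projective threefolds.

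\begin{theorem}[= Theorem \ref{global embedding}]\label{intro embedding}
Let $m\geq n(n+1)(n+21)$. Then sections of $K_X\otimes L^{\otimes m}$ define an injective holomorphic map $X\to\mathbb{P}^{2n+1}$ which is an immersion outside a closed analytic subset of codimension at least three.
\end{theorem}

For jets of order $s\geq0$ we use the constant
\[
\kappa(n,s):=n-1+e^2\Bigl(1+\frac sn\Bigr)^n .
\]

\begin{theorem}[= Theorem \ref{global jets}]\label{intro jets}
If $m>n(n+1)\kappa(n,s)+(n-2)(n+s)$, then $H^0(X,K_X\otimes L^{\otimes m})$ generates $s$-jets at every point outside a closed analytic subset of codimension at least three.
\end{theorem}

To describe the two ingredients, we define for an analytic subset $V$ and a point $x$ the \emph{Seshadri constant}
\[
\eps_V(x):=\inf\Bigl\{\frac{L\cdot C}{\mult_xC}\Bigm| C\subset V\text{ is an irreducible compact curve through }x\Bigr\},
\]
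with $\inf\emptyset=+\infty$. For $a>0$ we put $\Sigma_a:=\{x\in X\mid\eps_X(x)\leq a\}$. This is a closed analytic subset (Corollary \ref{analytic}).

On projective surfaces, Ein and Lazarsfeld \cite{EL93} bounded $\eps_X$ from below outside a countable set. In higher dimension, the bound $1/n$ of Ein, K\"uchle and Lazarsfeld \cite{EKL95} and its improvements \cite{Nak05,Bal22} concern very general points of $X$. Our first ingredient extends the picture for surfaces to every dimension.

\begin{theorem}[cf. Theorem \ref{codim one}]\label{intro Seshadri}
The set $\Sigma_{1/(n(n+1))}$ has codimension at least two.
\end{theorem}

The codimension is optimal: in the examples of Miranda and Viehweg \cite[Examples 5.2.1 and 5.2.2]{Laz04}, the set $\Sigma_a$ has codimension two with $a$ arbitrarily small. So Demailly's criterion \cite{Dem92}, which gives $s$-jets at $x$ when $m>(n+s)/\eps_X(x)$, cannot yield Theorem \ref{intro jets}. Our second ingredient shows that, at a bounded cost, one may disregard every curve through $x$ that leaves $\Sigma_a$, however singular it is at $x$.

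\begin{theorem}[= Theorem \ref{criterion}]\label{intro criterion}
Let $a>0$ satisfy $\Sigma_a\neq X$ and let $x\in X$. Then $H^0(X,K_X\otimes L^{\otimes m})$ generates $s$-jets at $x$ whenever
\[
m>\frac{\kappa(n,s)}{a}+\frac{n+s}{\eps_{\Sigma_a}(x)}.
\]
\end{theorem}

Both ingredients come from one observation. The number of linear conditions for a section to vanish to a given order at $x$ is bounded independently of $\eps_X(x)$. If these conditions forced a singularity along a curve passing through a point of large Seshadri constant, they would imply more independent conditions at that point than the bound allows. We combine this with the following tools.
\begin{itemize}
\item For Theorem \ref{intro Seshadri}, we use the differentiation argument of \cite{EL93,EKL95}, with the point moving only in a divisor. Counting jets along a Seshadri exceptional curve was used at very general points by Nakamaye \cite{Nak05}.
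\item For Theorem \ref{intro criterion}, we use a truncated form of the colength inequality of de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM04}. It produces a metric whose multiplier ideal is cosupported in $\Sigma_a\cup\{x\}$ near $x$.
\item As $x$ need not be isolated in this cosupport, we lift jets step by step along the multiplier ideal filtration, using a variant of the summation formula \cite{Mus02,Tkg06}.
\end{itemize}

\begin{remark}
We do not prove Fujita's very ampleness conjecture. Our bound is cubic, and we do not know whether the exceptional set in Theorem \ref{intro embedding} can be removed with a bound depending only on $n$. By Theorem \ref{intro criterion}, the only possible obstruction is a curve of very large multiplicity contained in $\Sigma_{1/(n(n+1))}$. No bound depending only on $n$ exists for singular positive metrics; see Remark \ref{singular}.
\end{remark}

\section{Singular Hermitian metrics and multiplier ideal sheaves}

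\subsection{Notation}

Fix a smooth metric $h$ on $L$ with $\omega:=\frac{i}{2\pi}\Theta_{L,h}>0$, and put $dd^c=\frac i\pi\partial\dbar$. A quasi-plurisubharmonic function $\varphi$ is \emph{$\lambda\omega$-psh} if $\lambda\omega+dd^c\varphi\geq0$. Then $h^me^{-2\varphi}$ has curvature at least $(m-\lambda)\omega$. The multiplier ideal sheaf $\sI(\varphi)$ consists of the germs $f$ with $|f|^2e^{-2\varphi}$ locally integrable, and $V(\sI(\varphi))$ is its zero set. We denote by $z$ local coordinates centered at the point $x$ under consideration, so that $\sI((n+s)\log|z|)=\fm_x^{s+1}$. We let $\rho_x$ be a compactly supported function, smooth outside $x$ and equal to $\log|z|$ near $x$.

For a non-zero coherent ideal $I$, we write $\log|I|$ for a quasi-plurisubharmonic function which is smooth outside $V(I)$ and locally equals $\frac12\log\sum|g_i|^2+O(1)$, where the $g_i$ generate $I$ (see \cite[Lemma 2.1]{DP04}). The log canonical threshold $\lct_x(I)$ is the smallest $t$ with $x\in V(\sI(t\log|I|))$, and $\lct_x(0):=0$. The ideal of an analytic subset $V$ is $I_V$.

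A \emph{sublevel domain} is a connected component $\Omega$ of some $X_c$. It is a weakly pseudoconvex K\"ahler manifold, relatively compact in $X$. Since $\varPsi$ is constant on irreducible compact subvarieties, $\Omega$ contains each one that meets it. If $X$ is compact, one may take $\Omega=X$ throughout. We put $R_k(\Omega):=H^0(\Omega,L^{\otimes k})$. A space of sections \emph{generates $j$-jets on $V$ at $x$} if, in a local trivialization, it maps onto $\cO_{V,x}/\fm_x^{j+1}$. We omit ``on $V$'' when $V=X$.

\subsection{Vanishing, approximation and splitting}

\begin{theorem}[{Nadel vanishing, \cite[Theorem 5.11]{Dem12}}]\label{Nadel}
Let $F$ be a line bundle on a sublevel domain $\Omega$ with a singular metric $h_F$ whose curvature is at least a positive multiple of $\omega$. Then $H^1(\Omega,K_X\otimes F\otimes\sI(h_F))=0$.
\end{theorem}

\begin{theorem}[{\cite{Kaz73,Ohs83}, cf. \cite[Theorem 1.1]{Wat24}}]\label{approximation}
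For $m\geq1$, the image of $H^0(X,K_X\otimes L^{\otimes m})$ in $H^0(X_c,K_X\otimes L^{\otimes m})$ is dense for uniform convergence on compact subsets.
\end{theorem}

Sections on $\Omega$ extend by zero to $X_c$, and jet spaces are finite dimensional. Hence, if $H^0(\Omega,K_X\otimes L^{\otimes m})$ generates $s$-jets at $x$, so does $H^0(X,K_X\otimes L^{\otimes m})$.

We also need the following analytic variant of the summation formula \cite{Mus02,Tkg06}.

\begin{lemma}\label{splitting}
Let $\phi,u,v$ be plurisubharmonic near $0\in\mathbb{C}^n$ and smooth outside a hypersurface, and let $0<\eta<1/2$. Then
\[
\sI(\phi+\max\{u,v\})_0\subset\sI((1-2\eta)u)_0+\sI(\phi+\eta v)_0 .
\]
\end{lemma}

\begin{proof}
Let $f$ belong to the left-hand side. We work on a small ball with the hypersurface removed, which is pseudoconvex. We may assume that $\phi,u,v<0$ and that $|f|^2e^{-2\phi-2\max\{u,v\}}$ is integrable there. Let $\chi$ be a smooth function of $u-v$, equal to $0$ for $u-v\leq-1$ and to $1$ for $u-v\geq1$. Consider the strictly plurisubharmonic weight
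\[
w:=\phi+(1-2\eta)u+\eta v+\eta\log(e^u+e^v)+|z|^2 .
\]
On $\{|u-v|\leq1\}$, which contains the support of $\dbar\chi$, we have
\[
w=\phi+\max\{u,v\}+O(1),\qquad i\partial\dbar w\geq\tfrac{\eta}{6}\,i\partial(u-v)\wedge\dbar(u-v).
\]
So $\dbar\chi$ is bounded with respect to $i\partial\dbar w$, and H\"ormander's estimate gives $g$ with $\dbar g=f\dbar\chi$ and $\int|g|^2e^{-2w}<\infty$.

The functions $f_1:=\chi f-g$ and $f_2:=(1-\chi)f+g$ are holomorphic and square integrable, so they extend across the hypersurface. We have $u\geq\max\{u,v\}-1$ on the support of $\chi$, and $v\geq\max\{u,v\}-1$ on the support of $1-\chi$. Moreover $w\leq\min\{(1-2\eta)u,\phi+\eta v\}+O(1)$. Therefore $f_1\in\sI((1-2\eta)u)_0$ and $f_2\in\sI(\phi+\eta v)_0$.
\end{proof}

\section{Seshadri constants on weakly pseudoconvex manifolds}

The results of this section are essentially known for projective manifolds; see \cite[Chapter 5]{Laz04}. They extend to our setting because non-compact subvarieties have infinite volume, a fact exploited by Takayama \cite{Tak98}.

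\subsection{Weights with an isolated pole}

\begin{lemma}\label{high order}
Let $G$ be an irreducible closed analytic subset of $X_c$ of dimension $d\geq1$, let $x\in G$ and let $0<a<\eps_G(x)$. Then there exist positive integers $k$ and $j>ak$ and a non-zero section of $L^{\otimes k}|_G$ whose germ at $x$ lies in $\fm_x^j$.
\end{lemma}

\begin{proof}
If $G$ is compact, then $L|_G$ is ample and $L^d\cdot G\geq\eps_G(x)^d\mult_xG>a^d\mult_xG$ by \cite[Proposition 5.1.9]{Laz04}. The claim follows by comparing the Hilbert polynomial of $G$ with the Hilbert--Samuel polynomial at $x$.

If $G$ is not compact, it suffices to show that $H^0(G,L^{\otimes k})$ is infinite dimensional for some $k$. Choose $p\in G$ and $c_0$ with $\varPsi(x)<c_0<\varPsi(p)$. Let $\tau$ be a smooth section of $L^{\otimes k}$ with compact support in $X_c\cap\{\varPsi>c_0\}$, holomorphic and non-zero near $p$. For a fixed large $k$ and all $N\geq0$, the bundle $L^{\otimes k}\otimes K_X^{-1}$ with the additional weight $w_N:=n\rho_p+N(\varPsi-c_0)$ has curvature at least $\omega$ on $X_c$. Hence we can solve $\dbar g_N=\dbar\tau$ on $X_c$ with
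\[
\int|g_N|^2e^{-2w_N}\leq C\int|\dbar\tau|^2e^{-2w_N}\longrightarrow0\qquad(N\to\infty).
\]
The holomorphic sections $\tau-g_N$ take the value $\tau(p)\neq0$ at $p$ and tend to $0$ uniformly near $x$. Since $G$ is irreducible, their restrictions to $G$ cannot lie in a finite dimensional space.
\end{proof}

\begin{proposition}\label{weight}
Let $V\subset X$ be a closed analytic subset, $\Omega$ a sublevel domain, $x\in V\cap\Omega$ and $0<a<\eps_V(x)$. Then there exist $\delta>0$ and an $\omega$-psh function $\psi$ on $\Omega$, locally bounded outside $x$, such that
\[
\psi=\max\{a\log|z|,\ \delta\log|I_V|\}+O(1)\quad\text{near }x .
\]
If $V=X$, the second entry of the maximum is omitted.
\end{proposition}

\begin{proof}
Let $\pi:Y\to X$ be the blow-up at $x$, with exceptional divisor $E$. For $b>0$, the form $\omega+b\,dd^c\rho_x$ on $X\setminus\{x\}$ extends to a smooth form $\theta_b$ on $Y$ with $\theta_b|_E>0$. Fix $b\in(0,a)$ so small that $\theta_b$ is K\"ahler. Let $\Omega\subset X_c$ and $c'>c$.

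\emph{Claim. For every closed analytic subset $Z$ of $\pi^{-1}(V\cap X_{c'})$, there is a smooth function $u$ with $\theta_a+dd^cu>0$ on a neighborhood in $Y$ of the compact set $K:=Z\cap\{\varPsi\circ\pi\leq c\}$.}

We use induction on $\dim Z$ and the gluing of \cite[Proposition 3.3]{DP04}. The case $\dim Z\leq0$ is clear. Discarding the components which miss $K$, we may assume that $Z$ has finitely many components. On each component $Z_i$ of positive dimension we define a function $u_i$ as follows.
\begin{itemize}
\item If $Z_i\subset E$, put $u_i:=0$.
\item If $Z_i\cap E=\emptyset$, put $u_i:=(b-a)\rho_x$.
\item Otherwise, take a section $\sigma$ on $\pi(Z_i)$ as in Lemma \ref{high order}. Put $t:=ak/j<1$ and $u_i:=\frac aj\log|\sigma|_{h^k}+((1-t)b-a)\rho_x$. Outside $E$ and the zeros of $\sigma$ we then have $\theta_a+dd^cu_i=(1-t)\theta_b$.
\end{itemize}
In each case $u_i$ is locally bounded above on $Z_i$. Outside a proper analytic subset of $Z_i$ it is smooth, and $\theta_a+dd^cu_i$ is at least a fixed positive multiple of $\theta_b$. Let $Z'$ be the union of these subsets, the singular locus of $Z$ and the isolated points of $Z$. For small $\delta'>0$, the functions $u_i+\delta'\log|I_{Z'}|$ define a smooth function $u''$ on the manifold $Z\setminus Z'$. It tends to $-\infty$ along $Z'$, and $(\theta_a+dd^cu'')|_Z>0$ at the points of $K\setminus Z'$.

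By induction there is a smooth $u'$ with $\theta_a+dd^cu'>0$ near the closure of a relatively compact neighborhood $U'$ of $Z'\cap K$. After subtracting a constant, $u'<u''-1$ on $K\cap\partial U'$. The set $K_1:=K\setminus\{p\in K\cap U'\mid u''(p)<u'(p)-1\}$ is compact in $Z\setminus Z'$. Extend $u''$ smoothly to a neighborhood of $K_1$ in $Y$ and add a large multiple of the squared distance to $Z$. Then $\theta_a+dd^cu''>0$ near $K_1$. Take a regularized maximum of $u'$ and $u''$, continued by $u''$ outside $U'$ and by $u'$ away from $K_1$. On a small neighborhood of $K$ this is the function in the Claim.

Apply the Claim to $Z=\pi^{-1}(V\cap X_{c'})$, which contains $E$. Then $\psi_1:=a\rho_x+u\circ\pi^{-1}$ is $\omega$-psh near the closure of a relatively compact neighborhood $U$ of $V\cap\{\varPsi\leq c\}$. It is smooth outside $x$ and equals $a\log|z|+O(1)$ near $x$. If $V=X$, we are done. Otherwise choose $\delta>0$ so that $\psi_2:=\delta\log|I_V|+A$ is $\omega$-psh on $X_{c'}$, and choose the constant $A$ so that $\psi_2>\psi_1$ on $\partial U\cap\{\varPsi\leq c\}$. Put $\psi:=\max\{\psi_1,\psi_2\}$ on $\Omega\cap U$ and $\psi:=\psi_2$ on $\Omega\setminus U$.
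\end{proof}

\subsection{Jets and the sets $\Sigma_a$}

\begin{lemma}\label{jets}
Let $V\subset X$ be a closed analytic subset and $x\in V\cap\Omega$.
\begin{itemize}
\item[$(a)$] If $\eps_V(x)>a>0$, then $R_k(\Omega)$ generates $(\lfloor ak\rfloor+1)$-jets on $V$ at $x$ for all large $k$.
\item[$(b)$] If $R_k(\Omega)$ generates $j$-jets on $V$ at $x$, then $\eps_V(x)\geq j/k$.
\end{itemize}
\end{lemma}

\begin{proof}
$(a)$ Choose $a'\in(a,\eps_V(x))$ and $\eta>0$ with $(1-2\eta)a'>a$. Let $\psi$ be given by Proposition \ref{weight} for $a'$. Choose $k_0$ such that $L^{\otimes k_0}\otimes K_X^{-1}$ has curvature at least $\omega$ on $\Omega$. By Theorem \ref{Nadel}, $R_k(\Omega)$ maps onto $\cO_x/\sI((k-k_0)\psi)_x$. By Lemma \ref{splitting}, this ideal lies in
\[
\sI\bigl((1-2\eta)(k-k_0)a'\log|z|\bigr)+\sI\bigl(\eta(k-k_0)\delta\log|I_V|\bigr),
\]
where the second term is absent if $V=X$. For large $k$ the first term lies in $\fm_x^{\lfloor ak\rfloor+2}$ and the second lies in $I_V$.

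$(b)$ Let $C\subset V$ be an irreducible compact curve through $x$, and let $\ell$ be a general linear form in $z$. A section whose $j$-jet on $V$ is $\ell^j$ has intersection number $j\mult_xC$ with $C$ at $x$. Since $C\subset\Omega$, we get $k\,L\cdot C\geq j\mult_xC$.
\end{proof}

\begin{corollary}\label{analytic}
The set $\Sigma_a$ is closed and analytic. Every $x\in\Omega$ has a neighborhood $U\subset\Omega$ such that, for all sufficiently divisible $k$, the space $R_k(\Omega)$ generates $\lceil ak\rceil$-jets at every point of $U\setminus\Sigma_a$.
\end{corollary}

\begin{proof}
Let $S_k\subset\Omega$ be the analytic set where $R_k(\Omega)$ does not generate $(\lfloor ak\rfloor+1)$-jets. By Lemma \ref{jets}, $\Sigma_a\cap\Omega=\bigcap_kS_k$. By the Noetherian property, on some neighborhood $U$ of $x$ this is the intersection of finitely many $S_{k_i}$. The orders of generated jets add under multiplication of sections, so any common multiple $k$ of the $k_i$ works.
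\end{proof}

\begin{lemma}\label{EKL}
Let $V\subset X$ be an irreducible closed analytic subset of dimension $d$, and let $V'\subsetneq V$ be a closed analytic subset. Then some $x\in V\setminus V'$ satisfies $1/\eps_V(x)\leq d$. In particular $\Sigma_a\neq X$ for $a<1/n$.
\end{lemma}

\begin{proof}
Among the irreducible compact subvarieties of $V$ not contained in $V'$, points included, choose one of maximal dimension and call it $G$.

The irreducible compact curves in $V$ which meet $G$ are contained in countably many irreducible compact subvarieties $G_i\subset V$. Indeed, the $1$-cycles in $V$ meeting $G$ form a closed analytic subset of the Barlet space \cite{BM19}. Consider one of its countably many irreducible components which contains a reduced irreducible curve. Such curves are dense in it, have the same degree, and lie in the compact set $\{\varPsi=\varPsi(G)\}$. By Bishop's theorem the component is compact, so its members sweep out a compact analytic set. We take for the $G_i$ the irreducible components of all these sets.

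By \cite[Theorem 1]{EKL95}, which allows singular projective varieties, a very general point $x\in G$ satisfies $1/\eps_G(x)\leq\dim G$. We may also require that $x\notin V'$, and that $x\in G_i$ only if $G\subset G_i$. In the latter case $G_i=G$ by maximality. So every irreducible compact curve in $V$ through $x$ lies in $G$, and $\eps_V(x)=\eps_G(x)$.
\end{proof}

\section{Conditions along curves and Seshadri constants in codimension one}

\subsection{Counting conditions}

For $u\in\mathbb{R}^d_{\geq0}$ we write $|u|:=u_1+\dots+u_d$. If a bounded region $P\subset\mathbb{R}^d_{\geq0}$ is stable under decreasing coordinates, then it contains at least $\mathrm{vol}(P)$ lattice points.

\begin{lemma}\label{colength}
Let $r$ be a positive integer and let $\fa\subset\cO_{\mathbb{C}^d,0}$ be an ideal with $\lct_0(\fa)\leq1/r$. Then
\[
\dim\cO/(\fa+\fm^{dr})\geq\frac{(dr)^d}{e\cdot d!}.
\]
\end{lemma}

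\begin{proof}
As in \cite{dFEM04}, we degenerate to a monomial ideal. Order the monomials by degree and then lexicographically. Let $\ini(\fa)$ be generated by the smallest monomials of the elements of $\fa$. For every $N$, the ideal $\ini(\fa)+\fm^N=\ini(\fa+\fm^N)$ is a flat limit of $\fa+\fm^N$ under a diagonal one-parameter group. So the two ideals have the same colength. Semicontinuity and subadditivity of thresholds \cite[Theorems 3.1 and 2.9]{DK01} give
\[
\lct_0(\ini(\fa))\leq\lct_0(\ini(\fa)+\fm^N)\leq\lct_0(\fa+\fm^N)\leq\frac1r+\frac dN .
\]
Hence $\lct_0(\ini(\fa))\leq1/r$. By Howald's theorem \cite{How01}, the point $(r,\dots,r)$ is not in the interior of the Newton polyhedron of $\ini(\fa)$. So there is a non-zero $w\in\mathbb{R}^d_{\geq0}$ with $w\cdot u\geq r|w|$ whenever $z^u\in\ini(\fa)$. The lattice points of
\[
P:=\{u\in\mathbb{R}^d_{\geq0}\mid |u|<dr,\ w\cdot u<r|w|\}
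\]
therefore give monomials outside $\ini(\fa)+\fm^{dr}$.

The point $(r,\dots,r)$ is the centroid of the simplex $\{u\in\mathbb{R}^d_{\geq0}\mid|u|=dr\}$. By Gr\"unbaum's inequality \cite{Gru60}, a closed half-space containing the centroid of a convex body contains at least $1/e$ of its volume. Apply this to $\{w\cdot u\leq r|w|\}$ and take the cone from the origin. This gives $\mathrm{vol}(P)\geq(dr)^d/(e\cdot d!)$.
\end{proof}

\begin{lemma}\label{along curve}
Let $\Gamma$ be a germ of a smooth curve at $y\in X$, let $\fb$ be a coherent ideal near $y$, and let $p>q$ be positive integers. Put $\ell:=\dim\cO_y/(\fb+\fm_y^p)$.
\begin{itemize}
\item[$(a)$] If $\fb$ vanishes to order at least $q$ at every point of $\Gamma$, then
\[\ell\geq\Bigl(p-\frac{n-1}{n}q\Bigr)\frac{q^{n-1}}{(n-1)!}.\]
\item[$(b)$] If $q=(n-1)r$ for an integer $r$, and $\lct_{y'}(\fb)\leq1/r$ at every point $y'\in\Gamma$, then
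\[\ell\geq(p-q)\frac{q^{n-1}}{e\cdot(n-1)!}.\]
\end{itemize}
\end{lemma}

\begin{proof}
Take coordinates $(z',z_n)$ centered at $y$ with $\Gamma=\{z'=0\}$.

$(a)$ We have $\fb\subset(z')^q$. So $\ell$ is at least the volume of $\{(u',u_n)\in\mathbb{R}^n_{\geq0}\mid|u'|<q,\ |u'|+u_n<p\}$, which is the stated number.

$(b)$ Regard $Q:=\cO/(\fb+(z')^q)$ as a coherent sheaf on the $z_n$-disc. Its fiber over $t$ is $\cO_{\mathbb{C}^{n-1},0}/(\fb_t+\fm^q)$, where $\fb_t$ is the restriction of $\fb$ to $\{z_n=t\}$. Thresholds do not increase under restriction \cite[Proposition 2.2]{DK01}. So Lemma \ref{colength} applies to every fiber and gives $\operatorname{rank}Q\geq q^{n-1}/(e\cdot(n-1)!)$. Since $\fm_y^p\subset(z')^q+(z_n^{p-q})$, we obtain
\[
\ell\geq\dim Q_0/z_n^{p-q}Q_0\geq(p-q)\operatorname{rank}Q .\qedhere
\]
\end{proof}

\subsection{Seshadri constants along a divisor}

\begin{theorem}\label{codim one}
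If $0<a<(\sqrt[n]{n+1}-1)/(2n)$, then $\Sigma_a$ has codimension at least two. This applies to $a=1/(n(n+1))$.
\end{theorem}

\begin{proof}
The last assertion amounts to $\sqrt[n]{n+1}-1>2/(n+1)$. This is checked directly for $n=2,3$. For $n\geq4$ it follows from $\sqrt[n]{n+1}-1>\frac1n\log(n+1)$.

Choose positive rational numbers $\alpha$ and $\gamma$ with
\[
a<\alpha<\gamma<\frac1{2n},\qquad(\alpha+\gamma)^n<(n+1)\gamma^n .
\]
By Lemma \ref{EKL}, $\Sigma_a\subset\Sigma_{2\gamma}\neq X$. Suppose that $\Sigma_a$ has an irreducible component $F$ of dimension $n-1$.

\emph{Step 1: a family of base loci.} By Lemma \ref{EKL} there is a smooth point $x_0$ of $F$ with $\eps_F(x_0)>\alpha$. Fix a sublevel domain $\Omega\ni x_0$. Take $k$ large, with $\alpha k$ and $\gamma k$ integers, such that
\begin{equation}\label{choice of k}
\binom{(\alpha+\gamma)k+n-1}{n}<\frac{(n+1)(\gamma k)^n}{n!}.
\end{equation}
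By Lemma \ref{jets} $(a)$, we may assume that a finite dimensional subspace $W\subset R_k(\Omega)$ generates $\alpha k$-jets on $F$ at $x_0$ and $2\gamma k$-jets at some point of $\Omega$. Then $W$ generates $2\gamma k$-jets outside a nowhere dense analytic subset $S\subset\Omega$. It also generates $\alpha k$-jets on $F$ at all points near $x_0$, so $\eps_F\geq\alpha$ there by Lemma \ref{jets} $(b)$.

For $t\in F\cap\Omega$, let $W_j(t)\subset W$ be the subspace of sections vanishing to order at least $j$ at $t$, as sections on $\Omega$. Choose a coordinate ball $T$ in the smooth part of $F\cap\Omega$ on which $\eps_F\geq\alpha$ and on which $W_{\alpha k}(t)$ and $W_{(\alpha+\gamma)k}(t)$ have constant dimensions. These spaces form holomorphic subbundles of $T\times W$, and
\[
B:=\{(t,y)\in T\times\Omega\mid\sigma(y)=0\text{ for all }\sigma\in W_{\alpha k}(t)\}
\]
is an analytic set.

\emph{Step 2: a component which dominates $\Omega$.} Every $t\in T$ lies on an irreducible compact curve $C_t$ with $L\cdot C_t<\alpha\mult_tC_t$. This inequality gives $\{t\}\times C_t\subset B$, and $C_t\not\subset F$ because $\eps_F(t)\geq\alpha$. Hence the diagonal $\Delta:=\{(t,t)\mid t\in T\}$ lies in the closure of $B\setminus(T\times F)$. So $\Delta$ lies in an irreducible component $B_1$ of $B$ which is not contained in $T\times F$.

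We claim that the projection $\pr:B_1\to\Omega$ has generic rank $n$. Let $H\supset\Delta$ be an irreducible component of $\pr^{-1}(F)$. As $F$ is a divisor, $\dim H=\dim B_1-1$. Since $T\subset\pr(H)\subset F$, the map $\pr|_H$ has generic rank $n-1$. Near a general point of $H$ we have $\pr^{-1}(F)=H$, so the fiber of $\pr$ at that point has dimension $\dim H-(n-1)=\dim B_1-n$. The claim follows from the semicontinuity of fiber dimensions.

In particular $\dim B_1>\dim T$. Let $(t_0,y)$ be a general point of $B_1$. Then $y\notin S$. Near $(t_0,y)$ the set $B_1$ is smooth, $\pr$ is a submersion, and $B_1\to T$ has smooth fibers of positive dimension. So there is a germ of a smooth curve $\Gamma\ni y$ with $\{t_0\}\times\Gamma\subset B_1$.

\emph{Step 3: differentiation.} Let $\sigma\in W_{(\alpha+\gamma)k}(t_0)$, and extend it to a holomorphic family $\sigma_t\in W_{(\alpha+\gamma)k}(t)$. A derivative in $t$ lowers the order of vanishing at the moving point $t$ by at most one. Hence $\partial_t^\beta\sigma_t\in W_{\alpha k}(t)$ for $|\beta|\leq\gamma k$, and all these derivatives of $(t,\zeta)\mapsto\sigma_t(\zeta)$ vanish on $B_1$. For $y'\in\Gamma$, take a local holomorphic section $\zeta\mapsto(\tau(\zeta),\zeta)$ of $\pr$ with $\tau(y')=t_0$. Taylor expansion in $t$ about $\tau(\zeta)$ gives
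\[
\sigma(\zeta)=O\bigl(|t_0-\tau(\zeta)|^{\gamma k+1}\bigr)=O\bigl(|\zeta-y'|^{\gamma k+1}\bigr).
\]
Thus the ideal $\fb$ generated by $W_{(\alpha+\gamma)k}(t_0)$ vanishes to order at least $\gamma k$ along $\Gamma$.

\emph{Step 4: counting.} Since $y\notin S$, the space $W/W_{(\alpha+\gamma)k}(t_0)$ maps onto $\cO_y/(\fb+\fm_y^{2\gamma k})$. The dimension of the source is at most the left-hand side of \eqref{choice of k}. By Lemma \ref{along curve} $(a)$ with $p=2\gamma k$ and $q=\gamma k$, the dimension of the target is at least the right-hand side. This is a contradiction.
\end{proof}

\section{Jets separation theorem on each sublevel set}

\subsection{Concentration of singularities}

The next proposition makes no assumption on $\eps_X(x)$.

\begin{proposition}\label{concentration}
Let $a>0$ satisfy $\Sigma_a\neq X$, let $\lambda>\kappa(n,s)/a$ be rational, and let $x\in\Omega$. Then there is a $\lambda\omega$-psh function on $\Omega$ of the form $\varphi=\frac1{2r}\log\sum_i|\sigma_i|^2_{h^k}$, with finitely many $\sigma_i\in R_k(\Omega)$, such that
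\[
\sI(\varphi)_x\subset\fm_x^{s+1}\qquad\text{and}\qquad V(\sI(\varphi))\subset\Sigma_a\cup\{x\}\ \text{ near }x .
\]
\end{proposition}

\begin{proof}
We have
\[
\frac{e\,(n+s)^n}{n(n-1)^{n-1}}=e\Bigl(1+\frac sn\Bigr)^n\Bigl(1+\frac1{n-1}\Bigr)^{n-1}<e^2\Bigl(1+\frac sn\Bigr)^n<\lambda a-(n-1).
\]
Hence every large integer $r$ satisfies
\begin{equation}\label{choice of r}
\binom{(n+s)r+n-1}{n}<\bigl(\lambda a-(n-1)\bigr)r\cdot\frac{((n-1)r)^{n-1}}{e\cdot(n-1)!}.
\end{equation}
Fix such an $r$ for which $k:=\lambda r$ is an integer and the conclusion of Corollary \ref{analytic} holds on a neighborhood $U$ of $x$. Let $W\subset R_k(\Omega)$ be the space of sections vanishing to order at least $(n+s)r$ at $x$. Its codimension is at most the left-hand side of \eqref{choice of r}. Let $\fb$ be the coherent ideal generated by $W$, and consider the analytic set
\[
Z:=\{y\in\Omega\mid\lct_y(\fb)\leq1/r\}.
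\]

Suppose that $(Z\cap U)\setminus\Sigma_a$ has positive dimension. Then it contains a germ of a smooth curve $\Gamma$ at some point $y$. With $p:=\lceil ak\rceil$, the space $R_k(\Omega)/W$ maps onto $\cO_y/(\fb+\fm_y^p)$. By Lemma \ref{along curve} $(b)$, the dimension of the latter is at least the right-hand side of \eqref{choice of r}, a contradiction.

So every irreducible component of the germ $(Z,x)$ is either $\{x\}$ or contained in $\Sigma_a$. In particular $\fb\neq0$. Take finitely many $\sigma_i\in W$ which generate $\fb$ near $x$. The resulting $\varphi$ is $\lambda\omega$-psh. Near $x$ it satisfies $V(\sI(\varphi))=Z$ and $\varphi\leq(n+s)\log|z|+O(1)$.
\end{proof}

\subsection{Lifting along the multiplier ideal filtration}

\begin{proposition}\label{lifting}
Let $V\subsetneq X$ be a closed analytic subset and $x\in V\cap\Omega$. Let $\varphi=\frac1{2r}\log\sum_i|\sigma_i|^2_{h^k}$ be a $\lambda\omega$-psh function on $\Omega$ with $\sI(\varphi)_x\subset\fm_x^{s+1}$ and $V(\sI(\varphi))\subset V$ near $x$. If
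\[
m>\lambda+\frac{n+s}{\eps_V(x)},
\]
then $H^0(\Omega,K_X\otimes L^{\otimes m})$ generates $s$-jets at $x$.
\end{proposition}

\begin{proof}
Choose $\mu>0$, $\nu>n+s$ and $\eta\in(0,1/2)$ with
\[
\lambda+\mu<m,\qquad \nu<\mu\,\eps_V(x),\qquad(1-2\eta)\nu=n+s .
\]
Apply Proposition \ref{weight} with $a=\nu/\mu$ and multiply by $\mu$. We obtain a $\mu\omega$-psh function $\psi$ on $\Omega$, locally bounded outside $x$, with
\[
\psi=\max\{\nu\log|z|,\,v\}+O(1)\quad\text{near }x .
\]
Here $v=\frac\delta2\log\sum|g_j|^2$, where $\delta>0$ and the $g_j$ generate $I_V$ near $x$.

Trivialize $K_X\otimes L^{\otimes m}$ near $x$. Let $J\subset\cO_x$ be the vector space spanned by $\fm_x^{s+1}$ and the germs of elements of $H^0(\Omega,K_X\otimes L^{\otimes m})$. We must show that $J=\cO_x$.

Let $t\in[0,1]$. The sheaf $\sI(t\varphi)/\sI(t\varphi+\psi)$ is supported at $x$, and Theorem \ref{Nadel} gives $H^1(\Omega,K_X\otimes L^{\otimes m}\otimes\sI(t\varphi+\psi))=0$. Hence $\sI(t\varphi)_x\subset J+\sI(t\varphi+\psi)_x$. Lemma \ref{splitting} applies to the last term, since $\varphi$ is plurisubharmonic up to a smooth function. As $\sI((1-2\eta)\nu\log|z|)=\fm_x^{s+1}\subset J$, we get
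\begin{equation}\label{step one}
\sI(t\varphi)_x\subset J+\sI(t\varphi+\eta v)_x .
\end{equation}

Next we find a positive integer $N$ such that
\begin{equation}\label{step two}
\sI(t\varphi+\eta v)_x\subset\sI\bigl((t+\tfrac1N)\varphi\bigr)_x\qquad\text{for }0\leq t\leq1-\tfrac1N .
\end{equation}
Take a common log resolution of the ideals $(\sigma_i)$ and $I_V$ over a small neighborhood of $x$ on which $V(\sI(\varphi))\subset V$. Let $E_l$ be the finitely many components of the resulting normal crossing divisor. Let $A_l$ be the log discrepancy of $E_l$, and let $\varphi_l$ and $v_l$ be the coefficients along $E_l$ of the pull-backs of $\varphi$ and $v$. For $t,\eta'\geq0$, a germ belongs to $\sI(t\varphi+\eta'v)_x$ if and only if, near the fiber over $x$, its pull-back vanishes along each $E_l$ to an order greater than $t\varphi_l+\eta'v_l-A_l$.

If $v_l=0$, the image of $E_l$ is not contained in $V$. Then $\sI(\varphi)$ is trivial at its general point, so $A_l>\varphi_l$. Thus $E_l$ imposes no condition on $\sI(t'\varphi)_x$ for $t'\leq1$. It therefore suffices to take $N$ with $\varphi_l/N\leq\eta v_l$ for all $l$ with $v_l>0$. This proves \eqref{step two}.

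By \eqref{step one} and \eqref{step two}, we have $\sI(\frac jN\varphi)_x\subset J+\sI(\frac{j+1}N\varphi)_x$ for $0\leq j<N$. Therefore $\cO_x\subset J+\sI(\varphi)_x=J$.
\end{proof}

\section{Global jets separation and embedding theorems}

\begin{theorem}\label{criterion}
Let $a>0$ satisfy $\Sigma_a\neq X$ and let $x\in X$. If $m>\kappa(n,s)/a+(n+s)/\eps_{\Sigma_a}(x)$, then $H^0(X,K_X\otimes L^{\otimes m})$ generates $s$-jets at $x$.
\end{theorem}

\begin{proof}
Put $V:=\Sigma_a\cup\{x\}$, so that $\eps_V(x)=\eps_{\Sigma_a}(x)$. Choose a rational number $\lambda>\kappa(n,s)/a$ with $m>\lambda+(n+s)/\eps_V(x)$. Apply Propositions \ref{concentration} and \ref{lifting} on a sublevel domain containing $x$, and then Theorem \ref{approximation}.
\end{proof}

\begin{theorem}[\textbf{Global jets separation}]\label{global jets}
If $m>n(n+1)\kappa(n,s)+(n-2)(n+s)$, then the closed analytic set $N$ where $H^0(X,K_X\otimes L^{\otimes m})$ does not generate $s$-jets has codimension at least three.
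\end{theorem}

\begin{proof}
Put $a:=1/(n(n+1))$ and $\Sigma:=\Sigma_a$. By Theorem \ref{codim one}, $\dim\Sigma\leq n-2$. For $x\notin\Sigma$ we have $\eps_\Sigma(x)=+\infty$, so $N\subset\Sigma$ by Theorem \ref{criterion}.

Let $V$ be an irreducible component of $\Sigma$. By Lemma \ref{EKL} there is a point $x\in V$, lying on no other component, with $1/\eps_V(x)\leq n-2$. Every irreducible curve in $\Sigma$ through $x$ lies in $V$, so $\eps_\Sigma(x)=\eps_V(x)$. Theorem \ref{criterion} then shows that $x\notin N$. Thus $N$ contains no component of $\Sigma$, and $\dim N\leq n-3$.
\end{proof}

\begin{theorem}[\textbf{Global embedding}]\label{global embedding}
Let $m>n(n+1)\kappa(n,1)+(n-2)(n+1)$, which holds for $m\geq n(n+1)(n+21)$. Then $2n+2$ sections of $K_X\otimes L^{\otimes m}$ define an injective holomorphic map $X\to\mathbb{P}^{2n+1}$ which is an immersion outside a closed analytic subset $N$ of codimension at least three.
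\end{theorem}

\begin{proof}
The numerical assertion follows from $\kappa(n,1)<n-1+e^3<n+20$. Let $N$ be given by Theorem \ref{global jets} for $s=1$. Since $m>n(n+3)/2$, the space $H:=H^0(X,K_X\otimes L^{\otimes m})$ separates any two distinct points of $X$, by \cite{AS95} in the compact case and by \cite{Tak98} in general. So $H$ maps onto the two-dimensional space of sections over every pair of distinct points and over every tangent direction at a point of $X\setminus N$. These subspaces of length two are parametrized by manifolds of dimensions $2n$ and $2n-1$.

We finish with the usual Baire argument. Given a compact set $Q$ of such subspaces, call a tuple in $H^{2n+2}$ good if it spans the sections over every member of $Q$. Good tuples form an open set. Any tuple lies in $H_0^{2n+2}$ for a finite dimensional $H_0\subset H$ with the same spanning property near $Q$. For each member of $Q$, the tuples in $H_0^{2n+2}$ which fail to span form a subvariety of codimension $2n+1>2n$. So good tuples are dense. Exhaust the parameter manifolds by countably many $Q$ and apply Baire's theorem in the Fr\'echet space $H^{2n+2}$.
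\end{proof}

\begin{corollary}
Let $L$ be an ample line bundle on a smooth projective threefold $X$, and let $m\geq240$. Then $|K_X\otimes L^{\otimes m}|$ defines an injective morphism which is an embedding outside a finite set. Each point $x$ of this set lies on one of the finitely many irreducible curves $C\subset\Sigma_{1/12}$ with $\mult_xC\geq\frac{m-235}{4}\,L\cdot C$. In particular, $K_X\otimes L^{\otimes m}$ is very ample if these curves are smooth.
\end{corollary}

\begin{proof}
We have $12\,\kappa(3,1)<235$, so Theorem \ref{global embedding} applies. By Theorem \ref{codim one}, $\dim\Sigma_{1/12}\leq1$. If $1$-jets are not generated at $x$, then Theorem \ref{criterion} gives $4/\eps_{\Sigma_{1/12}}(x)\geq m-235$. The infimum defining $\eps_{\Sigma_{1/12}}(x)$ is taken over finitely many curves, so it is attained.
\end{proof}

\begin{remark}\label{singular}
Positivity of $L$ cannot be weakened to singular positivity in these bounds. On the Hirzebruch surface $\mathbb{F}_d$, with negative section $C_0$ and fiber $f$, the bundle $L=\cO(C_0+f)$ is big, hence singular positive. But
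\[
K_{\mathbb{F}_d}\otimes L^{\otimes m}=\cO\bigl((m-2)C_0+(m-d-2)f\bigr)
\]
has no non-zero section for $m\leq d+1$. The same holds on the product of $\mathbb{F}_d$ with a disc or with $\mathbb{C}$. For singular metrics, any bound must therefore involve a further quantity, such as the constant $C$ in \cite[Theorem 1.2]{Wat24}.
\end{remark}

\begin{thebibliography}{BBMT14}
\bibitem[AS95]{AS95} U. Angehrn and Y.-T. Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. \textbf{122} (1995), 291--308.
\bibitem[Bal22]{Bal22} F. Balla\"y, \emph{Lower bounds for Seshadri constants via successive minima of line bundles}, arXiv:2203.07149.
\bibitem[BM19]{BM19} D. Barlet and J. Magn\'usson, \emph{Complex analytic cycles I}, Springer, 2019.
\bibitem[BBMT14]{BBMT14} A. Bayer, A. Bertram, E. Macr\`i and Y. Toda, \emph{Bridgeland stability conditions on threefolds II: an application to Fujita's conjecture}, J. Algebraic Geom. \textbf{23} (2014), 693--710.
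\bibitem[Dao26]{Dao26} K. Dao, \emph{Fujita's very ampleness conjecture for $\mathbb{P}^{n-1}$-bundles over curves}, arXiv:2611.09532.
\bibitem[dFEM04]{dFEM04} T. de Fernex, L. Ein and M. Musta\c{t}\u{a}, \emph{Multiplicities and log canonical threshold}, J. Algebraic Geom. \textbf{13} (2004), 603--615.
\bibitem[Dem92]{Dem92} J.-P. Demailly, \emph{Singular Hermitian metrics on positive line bundles}, Lecture Notes in Math. \textbf{1507}, Springer, 1992, 87--104.
\bibitem[Dem96]{Dem96} J.-P. Demailly, \emph{Effective bounds for very ample line bundles}, Invent. Math. \textbf{124} (1996), 243--261.
\bibitem[Dem12]{Dem12} J.-P. Demailly, \emph{Analytic methods in algebraic geometry}, International Press, 2012.
\bibitem[DK01]{DK01} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001), 525--556.
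\bibitem[DP04]{DP04} J.-P. Demailly and M. P\u{a}un, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. \textbf{159} (2004), 1247--1274.
\bibitem[EKL95]{EKL95} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995), 193--219.
\bibitem[EL93]{EL93} L. Ein and R. Lazarsfeld, \emph{Seshadri constants on smooth surfaces}, Ast\'erisque \textbf{218} (1993), 177--186.
\bibitem[Fuj87]{Fuj87} T. Fujita, \emph{On polarized manifolds whose adjoint bundles are not semipositive}, Adv. Stud. Pure Math. \textbf{10} (1987), 167--178.
\bibitem[Gr\"u60]{Gru60} B. Gr\"unbaum, \emph{Partitions of mass-distributions and of convex bodies by hyperplanes}, Pacific J. Math. \textbf{10} (1960), 1257--1261.
\bibitem[Han26]{Han26} J. Han, \emph{A linear bound for Fujita's freeness conjecture}, arXiv:2609.01574.
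\bibitem[How01]{How01} J. Howald, \emph{Multiplier ideals of monomial ideals}, Trans. Amer. Math. Soc. \textbf{353} (2001), 2665--2671.
\bibitem[Kaz73]{Kaz73} H. Kazama, \emph{Approximation theorem and application to Nakano's vanishing theorem for weakly 1-complete manifolds}, Mem. Fac. Sci. Kyushu Univ. \textbf{27} (1973), 221--240.
\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.
\bibitem[Mus02]{Mus02} M. Musta\c{t}\u{a}, \emph{The multiplier ideals of a sum of ideals}, Trans. Amer. Math. Soc. \textbf{354} (2002), 205--217.
\bibitem[Nak05]{Nak05} M. Nakamaye, \emph{Seshadri constants at very general points}, Trans. Amer. Math. Soc. \textbf{357} (2005), 3285--3297.
\bibitem[Ohs83]{Ohs83} T. Ohsawa, \emph{Cohomology vanishing theorems on weakly 1-complete manifolds}, Publ. RIMS \textbf{19} (1983), 1181--1201.
\bibitem[OAI26]{OAI26} OpenAI, \emph{Fujita's freeness conjecture}, preprint, September 2026, github.com/openai/math.
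\bibitem[Rei88]{Rei88} I. Reider, \emph{Vector bundles of rank 2 and linear systems on algebraic surfaces}, Ann. of Math. \textbf{127} (1988), 309--316.
\bibitem[Siu96]{Siu96} Y.-T. Siu, \emph{Effective very ampleness}, Invent. Math. \textbf{124} (1996), 563--571.
\bibitem[Tkg06]{Tkg06} S. Takagi, \emph{Formulas for multiplier ideals on singular varieties}, Amer. J. Math. \textbf{128} (2006), 1345--1362.
\bibitem[Tak98]{Tak98} S. Takayama, \emph{Adjoint linear series on weakly 1-complete K\"ahler manifolds I: global projective embedding}, Math. Ann. \textbf{311} (1998), 501--531.
\bibitem[Wat24]{Wat24} Y. Watanabe, \emph{Bigness of adjoint linear subsystem and approximation theorems with ideal sheaves on weakly pseudoconvex manifolds}, arXiv:2412.02007.
\end{thebibliography}

\end{document}
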